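# Sharp $L^p$ bounds for maximal averages in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal operator over dilates of a $k$-dimensional submanifold of $\mathbb R^{k+2}$, $k\ge2$, is bounded on $L^p$ exactly for $p>(k+1)/k$, provided that its height functions have at worst fold singularities. For hyperbolic surfaces in $\mathbb R^4$ this lowers the known exponent $8/5$ to the optimal $3/2$. The main step is a square function estimate, obtained from trilinear restriction and an induction on scales.

## 1. Introduction

### 1.1. Main results

Let $Y\subset\mathbb R^k$ be open, $\Gamma\colon Y\to\mathbb R^n$ a smooth immersion and $\chi\in C_c^\infty(Y)$. Put
$$A_tf(x)=\int f(x-t\Gamma(y))\chi(y)\,dy,\qquad Mf=\sup_{t>0}|A_tf|,\qquad m(\xi)=\int e^{i\xi\cdot\Gamma(y)}\chi(y)\,dy .$$
Stein [19] showed that for spheres of dimension $k\ge2$ the operator $M$ is bounded on $L^p$ if and only if $p>(k+1)/k$. We ask whether this range survives in codimension two.

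The difficulty is that degenerate normal directions are usually unavoidable. The Hessian determinant of the height function $\xi\cdot\Gamma$ is a form of degree $k$ on the normal plane. It has a real zero at every point if $k$ is odd, and at every hyperbolic point of a surface in $\mathbb R^4$. The natural nondegeneracy condition is therefore the following.

> **(F)** If $\xi\ne0$ and $y\in\operatorname{supp}\chi$ is a critical point of $\xi\cdot\Gamma$, then either the Hessian at $y$ is invertible, or its kernel is a line $\mathbb Rv$ and $\partial_v^3(\xi\cdot\Gamma)(y)\neq0$.

Critical points of the second kind are called *folds*. For curves in $\mathbb R^3$, (F) says that curvature and torsion do not vanish. In codimension two, (F) holds at a given point for an open dense set of $3$-jets.

**Theorem 1.1.** *Let $k\ge2$ and $n\in\{k+1,k+2\}$. Assume (F), and let $\chi\ge0$ be nonzero. Then $M$ is bounded on $L^p(\mathbb R^n)$ if and only if $p>(k+1)/k$.*

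For instance, a small piece of $(u,z,u^2+z^3,1+z^2+u^3)$ about the origin has critical exponent $3/2$. For surfaces of arbitrary codimension we obtain a sharp criterion in terms of Fourier decay.

**Theorem 1.2.** *Let $k=2$ and $n\geq3$. Suppose that for every $\chi\in C^\infty_c(Y)$ there is $a>3/4$ with $|m(\xi)|\lesssim|\xi|^{-a}$. Then, for every nonzero $\chi\ge0$, the operator $M$ is bounded on $L^p$ if and only if $p>3/2$. The statement is false with $a=3/4$.*

The upper bounds in both theorems come from the following estimate.

**Theorem 1.3.** *Let $k\ge 2$, $n\in\{k+1,k+2\}$ and $p=(k+1)/k$, and assume (F). If $\widehat f$ is supported where $|\xi|\sim\lambda\ge1$, then for every $\varepsilon>0$*
$$\Big\|\Big(\int_1^2|A_tf|^2dt\Big)^{1/2}\Big\|_p\lesssim_\varepsilon\lambda^{-1/2+\varepsilon}\|f\|_p .$$

### 1.2. Comparison with previous results

Rubio de Francia [18] proved that Fourier decay of order $a>1/2$ gives boundedness for $p>1+1/(2a)$; see also Greenleaf [10]. This is sharp when there are no folds, for then $a=k/2$. Surfaces in $\mathbb R^4$ of that kind, modelled on the complex parabola, were studied further by Ham and Ko [12]. A fold lowers $a$ to $k/2-1/6$, and [18] then gives $p>(3k+2)/(3k-1)$. For $k=2$ this is $p>8/5$. We know of no earlier improvement of that range in codimension two. Theorem 1.2 shows that, for surfaces, the decay needed for Stein's range is any $a>3/4$, where [18] needs $a=1$.

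Hypersurfaces are better understood. Folds in $\mathbb R^3$ were treated by Buschenhenke, Dendrinos, Ikromov and Müller [6], and higher singularities in [7, 13, 14]. Folds of a hypersurface lie over a set of measure zero, which supplies a gain. In codimension two they typically lie over an open set, and that gain is lost.

For nondegenerate curves the sharp range is $p>n$. This is due to Bourgain [4] for $n=2$, and to Ko–Lee–Oh [15] and Beltran–Guo–Hickman–Seeger [2] for $n=3$. The general case is in Gan–Oh–Shin [9], which also surveys the intermediate results. These theorems concern $p>2$.

We do not treat singularities worse than folds. On a generic closed surface in $\mathbb R^4$ these can occur along curves, and Theorem 1.1 applies away from them.

### 1.3. Overview of the argument

The fold frequencies form a cone. As in [17, 2], we decompose according to the distance $\theta^2$ from it. For $k=2$, interpolation between $L^1$ and $L^2$ loses $\theta^{-1/3}$ at $p=3/2$.

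To recover this loss we estimate the adjoint in $L^3$. Where the cone is curved we use the broad/narrow method of Bourgain and Guth [5] together with trilinear restriction, as Lee and Vargas [16] did for the light cone. The broad terms are controlled by $L^2$ norms on certain boxes, similar to the wave envelopes of [11]. These norms are small because such a box only sees the input near a set of dimension $k+1$. This localisation is a variant of the Fefferman–Stein argument [8].

The curvature of the cone may vanish, for example over parabolic points. We cover the corresponding frequencies by boxes, rescale each box, and close an induction on scales.

**Outline of the paper.** In §2 we pass from Theorem 1.3 to the maximal bound. In §3 we reduce to a model estimate, which is proved in §§4–5 from two auxiliary results. These are established in §6 and §7. Theorem 1.2 is proved in §8 and the necessary conditions in §9.

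**Notational conventions.** Throughout, $r=k+1$ and $\|H\|_{q,2}=\|(\int_1^2|H(\cdot,t)|^2dt)^{1/2}\|_{L^q(\mathbb R^n)}$. Implicit constants never depend on $\lambda$ or on the parameter $T$ below. In factors $\lambda^{C\varepsilon}$, the constant $C$ depends only on $k$. Stationary phase and van der Corput's lemma are used as in [20, Ch. VIII].

## 2. Square function vs maximal bounds

We deduce the sufficiency in Theorem 1.1 from Theorem 1.3. Let $P_j$ be Littlewood–Paley projections and $M_jf=\sup_{1\le t\le2}|A_tP_jf|$.

The derivative $\partial_tA_tf$ is a sum of averages of the $\partial_if$, with cutoffs $-\chi\Gamma_i$. Also $\sup|G|^2\lesssim\|G\|_2^2+\|G\|_2\|G'\|_2$ on $[1,2]$. Hence Theorem 1.3 shows that $M_j$ has norm $O(2^{j\varepsilon})$ on $L^{(k+1)/k}$. The decay $|m(\xi)|\lesssim|\xi|^{-k/2+1/6}$, which follows from (F) as in Lemma 4.1(a), gives the norm $O(2^{-j/3})$ on $L^2$. So for $(k+1)/k<p<2$ there is $c>0$ with $\|M_j\|_{p\to p}\lesssim2^{-cj}$.

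A standard bootstrap gives the global bound. Let $\mathfrak M<\infty$ be the $L^p$ norm of $f\mapsto\sup_{2^{-L}\le t\le2^{L}}|A_tf|$. For $j\geq1$ consider
$$(f_l)_{l}\longmapsto\Big(\sup_{2^l\le t\le2^{l+1}}|A_tP_{j-l}f_l|\Big)_{-L\le l<L}.$$
By scaling, this map has norm $O(2^{-cj})$ on $L^p(\ell^p)$. By positivity and the Hardy–Littlewood theorem, it has norm $O(\mathfrak M)$ on $L^p(\ell^\infty)$. Its norm on $L^p(\ell^2)$ is therefore $O(2^{-cjp/2}\mathfrak M^{1-p/2})$.

Apply this to widened Littlewood–Paley pieces of $f$ and sum in $j$. The low frequencies are dominated by the Hardy–Littlewood function, so $\mathfrak M\lesssim1+\mathfrak M^{1-p/2}$. Thus $\mathfrak M$ is bounded independently of $L$. Larger $p$ follow by interpolation with $L^\infty$.

## 3. Symmetries and model submanifolds

### 3.1. The adjoint operator

For $a\in C_c^\infty(\mathbb R^n)$ and $\lambda\ge1$ define
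$$\mathcal TH(x)=\int_1^2\!\!\int\big(a(D/\lambda)H(\cdot,t)\big)(x+t\Gamma(y))\,\chi(y)\,dy\,dt .$$
By duality, Theorem 1.3 asks for $\|\mathcal TH\|_r\lesssim\lambda^{-1/2+\varepsilon}\|H\|_{r,2}$ when $a$ is supported in an annulus.

**Lemma 3.1.** *Suppose $|\Gamma|\lesssim T$ on $\operatorname{supp}\chi$, where $T\ge1$. Then*
$$\|\mathcal TH\|_2\le\sup_{\xi,\,1\le t\le2}|a(\xi/\lambda)m(t\xi)|\,\|H\|_{2,2},\qquad\|\mathcal TH\|_\infty\lesssim(T\lambda)^{1/2}\|H\|_{\infty,2}.$$
*If the supremum is $O(\lambda^{-k/2})$, then $\|\mathcal TH\|_r\lesssim T^{1/2-1/r}\lambda^{-1/2}\|H\|_{r,2}$.*

*Proof.* The first bound follows from Plancherel's theorem. The second follows from the inequality
$$\big\|\lambda^n(1+\lambda|x-t\gamma|)^{-n-1}\big\|_{1,2}\lesssim(T\lambda)^{1/2}\qquad(|\gamma|\lesssim T).\tag{3.1}$$
To see (3.1), cut $[1,2]$ into about $T\lambda$ equal intervals; each contributes $O((T\lambda)^{-1/2})$. Interpolation gives the last assertion. ∎

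### 3.2. Rescaling at a fold

Let $n=k+2$, write $y=(u,z)\in\mathbb R\times\mathbb R^{k-1}$, and suppose that
$$\Gamma(y)=\Gamma_0+(y,g_1(y),g_0(y)).\tag{3.2}$$
For $\xi_n>0$ write $\xi=\xi_n(\omega,1)$ with $\omega=(\eta,w)\in\mathbb R^k\times\mathbb R$. Set $\varphi_w=g_0+wg_1$. Then $\xi\cdot(\Gamma-\Gamma_0)=\xi_n(\eta\cdot y+\varphi_w(y))$.

Fix $(y_0,w_0)$ such that $\nabla_z^2\varphi_{w_0}(y_0)$ is invertible, $\nabla^2\varphi_{w_0}(y_0)v=0$ for some $v=(1,v')$, and $\partial_v^3\varphi_{w_0}(y_0)\ne0$. Put
$$\sigma=\partial_v^2g_1(y_0),\qquad b=\nabla_z\partial_vg_1(y_0).\tag{3.3}$$
Choose $\gamma\in\mathbb R$ with $\gamma^3\partial_v^3\varphi_{w_0}(y_0)=1$. Choose a matrix $V$ such that $V^\top\nabla_z^2\varphi_{w_0}(y_0)V$ is the matrix of a form $Q(z)=\sum\pm z_i^2$. For small $s>0$ and $0<\kappa\le1$ define
$$E(\tilde u,\tilde z)=s\gamma\tilde u\,v+s^{3/2}(0,V\tilde z).$$
For a function $g$, let $g^\flat(\tilde y)=g(y_0+E\tilde y)-g(y_0)-\nabla g(y_0)\cdot E\tilde y$. Set
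$$\tilde g_0=s^{-3}\varphi_{w_0}^\flat,\qquad\tilde g_1=\kappa s^{-3}g_1^\flat .$$
Define new frequency variables by $\xi_n=s^{-3}\tilde\xi_n$ and $\omega=\Lambda(\tilde\omega)$, where $\Lambda$ is the affine map
$$w=w_0+\kappa\tilde w,\qquad\eta=-\nabla\varphi_w(y_0)+s^3E^{-\top}\tilde\eta .$$
Then $\tilde\xi=L^\top\xi$ for a linear map $L$ with $\|L^{-1}\|\lesssim s^{-3}$. Direct substitution gives
$$\tilde\Gamma(\tilde y):=L^{-1}\Gamma(y_0+E\tilde y)=L^{-1}\Gamma(y_0)+(\tilde y,\tilde g_1(\tilde y),\tilde g_0(\tilde y)).$$
Let $\mathbb B=\{|u|<10,\ |z|<10\}$.

**Lemma 3.2.** *For $N\ge4$,*
$$\|\tilde g_0-\tilde u^3/6-Q(\tilde z)/2\|_{C^N(\mathbb B)}\lesssim s^{1/2},\qquad\|\tilde g_1\|_{C^N(\mathbb B)}\lesssim\kappa\,(1+|\sigma|s^{-1}+|b|s^{-1/2}).$$
*Conjugation by $L$ turns $\mathcal T$ into $|\det E|$ times the corresponding operator for $\tilde\Gamma$ at frequency $s^3\lambda$, with the transported cutoff and symbol. Here $|\det E|\sim s^{1+3(k-1)/2}$.*

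*Proof.* A derivative in $\tilde u$ contributes a factor $s$, and a derivative in $\tilde z$ contributes $s^{3/2}$. The two bounds therefore follow from Taylor's theorem and the choice of $v,\gamma,V$. The rest is a change of variables. ∎

### 3.3. The model estimate

Fix a small $\delta>0$ depending only on $k$. Given $N$, call a smooth map (3.2) on $\mathbb B$ a *model* if, for some choice of signs in $Q$,
$$\|g_0-u^3/6-Q(z)/2\|_{C^N(\mathbb B)}\le\delta,\qquad\|g_1\|_{C^N(\mathbb B)}\le\delta .$$
Call $(\Gamma,\chi,a,T)$ *admissible* if:

- $\Gamma$ is a model, $T\ge1$ and $|\Gamma_0|\le T$;
- $\chi\in C_c^\infty(\mathbb B)$, and $a$ is supported in $\{1\le\xi_n\le2,\ |\omega|\le1\}$;
- $\chi$ and $a$ have $C^N$ norm at most $1$.

**Theorem 3.3.** *For each $\varepsilon>0$ there is $N$ such that, uniformly over admissible data and $\lambda\ge1$,*
$$\|\mathcal TH\|_r\lesssim T^{1/2-1/r}\lambda^{-1/2+\varepsilon}\|H\|_{r,2}.\tag{3.4}$$

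*Proof of Theorem 1.3, assuming Theorem 3.3.* By compactness we may localise $\chi$ and $a$ to small neighbourhoods of points $y_0$ and $\xi_0$. If $y_0$ is not a degenerate critical point of $\xi_0\cdot\Gamma$, Lemma 3.1 applies.

Otherwise $y_0$ is a fold. Suppose first that $n=k+2$. After a linear change of coordinates and a reparametrisation, $\Gamma$ has the form (3.2), $\xi_0=\frac32e_n$, and the kernel is spanned by $e_1$. Apply Lemma 3.2 with $w_0=0$, choosing first $s$ and then $\kappa$ small. This produces a model, and Theorem 3.3 applies.

If $n=k+1$, add a coordinate $x_*$ and take $g_1=0$. Multiply $a$ by a narrow bump in the new frequency variable. Apply the preceding case to $H(x,t)h(x_*)$, with $\widehat h$ supported near $0$. ∎

## 4. Proof of Theorem 3.3: the fold cone

Let $\Gamma$ be a model. Write $\eta=(\eta_1,\eta')$ and $\vartheta=(\eta',w)\in\mathbb R^k$, with $|\vartheta|\le3$. The phase $\eta\cdot y+\varphi_w(y)$ has a unique critical point $Z(u,\vartheta)$ in $z$, and it is nondegenerate. Write the critical value as $\eta_1u+\Phi(u,\vartheta)$.

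Since $\partial_u^3\Phi=1+O(\delta)$, the function $\partial_u^2\Phi$ has a unique zero $u(\vartheta)$. Define
$$y(\vartheta)=(u,Z),\qquad v(\vartheta)=(1,\partial_uZ),\qquad\psi(\vartheta)=-\partial_u\Phi,$$
all evaluated at $u=u(\vartheta)$. Put
$$U(\omega)=\eta_1-\psi(\vartheta),\qquad\Sigma=\{U=0\},\qquad P(\vartheta)=(\psi(\vartheta),\vartheta,1).$$
The function $P(\vartheta)\cdot\Gamma$ has a fold at $y(\vartheta)$, with kernel spanned by $v(\vartheta)$. Let $\sigma(\vartheta)$ and $b(\vartheta)$ be the quantities (3.3) at this fold. By Taylor's theorem,
$$\eta_1+\partial_u\Phi(u,\vartheta)=U(\omega)+\big(\tfrac12+O(\delta)\big)(u-u(\vartheta))^2.\tag{4.1}$$

**Lemma 4.1.**

*(a) For $|\omega|\le3$ and $\xi_n\ge1$, we have $|m(\xi)|\lesssim|\xi|^{-k/2}(|U|+|\xi|^{-2/3})^{-1/4}$.*

*(b) The vector $d\Gamma(y(\vartheta))v(\vartheta)$ is orthogonal to $P(\vartheta)$ and to every $\partial_iP(\vartheta)$.*

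*(c) For $X=(-\nabla_zg_1(y(\vartheta)),1)$ we have $\partial_X^2\psi(\vartheta)\sim\sigma(\vartheta)^2$.*

*Proof.* (a) Stationary phase in $z$ gives the factor $|\xi|^{-(k-1)/2}$. The third derivative test bounds the remaining integral by $|\xi|^{-1/3}$. If $|U|=\theta^2\ge|\xi|^{-2/3}$, use the first derivative test and (4.1) where $|u-u(\vartheta)|\le\theta/2$, and the second derivative test elsewhere. This gives the bound $(|\xi|\theta)^{-1/2}$.

(b) Orthogonality to $P$ holds because $y(\vartheta)$ is a critical point. Since $\nabla_\vartheta\Phi=(Z,g_1(u,Z))$, we have $\nabla\psi=-(v',\partial_vg_1)$. This is the remaining assertion.

(c) Let $y_0=(u_0,z_0)=y(\vartheta)$ and $\omega_t=(\psi(\vartheta),\vartheta)+t(-\nabla g_1(y_0),1)$. The point $y_0$ is critical for every $\omega_t$. The reduced phase thus has first derivative $0$ at $u_0$. Its second derivative there is a Schur complement of the Hessian, equal to $t\sigma+O(t^2)$. The minimum of its first derivative is therefore
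$$U(\omega_t)=-\frac{t^2\sigma^2}{2\,\partial_u^3\Phi(u_0,\vartheta)}+O(t^3).$$
Since $\eta_1$ is affine in $t$, (c) follows. ∎

The map $E$ preserves the family of planes $\{u=\text{const}\}$. Hence these constructions commute with the rescaling of §3.2. If $\tilde\Gamma$ is a model and $\omega=\Lambda(\tilde\omega)$, then
$$y(\vartheta)=y_0+E\tilde y(\tilde\vartheta),\qquad v(\vartheta)=(s\gamma)^{-1}E\tilde v(\tilde\vartheta),\qquad U(\omega)=s^2\gamma^{-1}\tilde U(\tilde\omega).\tag{4.2}$$

## 5. Proof of Theorem 3.3: the main argument

### 5.1. Two ingredients

The first ingredient handles the curved part of the cone.

**Proposition 5.1.** *Let $\varepsilon>0$, and let $N$ be large in terms of $\varepsilon$ and $k$. Suppose the data are admissible and, for some $c>0$, we have $|\sigma(\vartheta)|\ge c$ on $\operatorname{supp}a\cap\{|U|\le c\}$. Then (3.4) holds, with a constant that also depends on $c$.*

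The second concerns the remaining part. For small $s$, let
$$\mathcal P=\{\omega\in\Sigma:\ |\omega|\le2,\ |\sigma(\vartheta)|\le s^2\}.$$
At each $\omega\in\mathcal P$, rescale about $(y(\vartheta),w)$ with the parameters $s$ and
$$\kappa(\vartheta)=\frac{c_0\sqrt s}{|b(\vartheta)|+\sqrt s}.$$
By Lemma 3.2, the result is again a model once $c_0$ and $s$ are small in terms of $N$. Write $\Lambda_\omega$ for the frequency map, and put $R_\omega(t)=\Lambda_\omega(\{|\tilde\omega|\le t\})$. This is an ellipsoid centred at $\omega$.

**Lemma 5.2.** *There is a finite set $I\subset\mathcal P$ with the following properties, where all constants are independent of $s$.*

*(i) The sets $R_\omega(1/8)$, $\omega\in I$, cover $\mathcal P$.*

*(ii) Each $R_\omega(1)$, $\omega\in I$, meets $O(1)$ others. If it meets $R_{\omega'}(1)$, the linear part of $\Lambda_{\omega'}^{-1}\Lambda_\omega$ has norm $O(1)$.*

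*(iii) $\#I\lesssim s^{-3(k-1)/2-e}$, where $e=0$ if $k=2$ and $e=1/2$ if $k\ge3$.*

### 5.2. Induction on scales

Let $\mathfrak N(\lambda)$ be the least constant such that
$$\|\mathcal TH\|_r\le\mathfrak N(\lambda)\,T^{1/2-1/r}\lambda^{-1/2}\|H\|_{r,2}$$
for all admissible data. By Lemma 3.1, $\mathfrak N$ is bounded on bounded sets. We claim that, for $\lambda\ge s^{-3}$,
$$\mathfrak N(\lambda)\le C\,\mathfrak N(s^3\lambda)+C_s\lambda^\varepsilon,\tag{5.1}$$
with $C$ independent of $s$. If we fix $s$ with $Cs^{3\varepsilon}\le1/2$, iteration of (5.1) proves Theorem 3.3.

Enumerate $I$ by an index $i$. Let $\pi$ be a bump which equals $1$ on $\{|\tilde\omega|\le1/4\}$ and is supported in $\{|\tilde\omega|\le1/2\}$. Put $\pi_i=\pi\circ\Lambda_i^{-1}$ and
$$a=a_*+\sum_ia_i,\qquad a_i=a\,\pi_i\prod_{i'<i}(1-\pi_{i'}),\qquad a_*=a\prod_i(1-\pi_i).$$
By (i), $a_*$ vanishes within some distance $c(s)>0$ of $\mathcal P$. So Proposition 5.1 applies to it, and it contributes $O_s(\lambda^\varepsilon)$ to (5.1).

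For each $i$, split $\chi$ smoothly into a part supported in $\{\tilde y\in\mathbb B\}$ and a part vanishing on $\{|\tilde u|,|\tilde z|\le8\}$. For $\omega\in R_i(1)$, it follows from (4.1) and (4.2) that the gradient of the phase is $\gtrsim_s1$ on the support of the second part. By Lemma 3.1, these parts contribute $O_s(1)$.

Let $\mathcal T_i$ be the operator formed with $a_i$ and the first part of $\chi$. By (ii), its rescaled data are admissible up to constant factors, with $T$ replaced by $O(s^{-3}T)$. Lemma 3.2 gives
$$\|\mathcal T_iH\|_r\lesssim s^{1+\frac{3(k-1)}2-3+\frac3r}\,\mathfrak N(s^3\lambda)\,T^{1/2-1/r}\lambda^{-1/2}\|H\|_{r,2}.$$

Choose Fourier multipliers $\Pi_i$ whose symbols equal $1$ on $\operatorname{supp}a_i(\cdot/\lambda)$, are supported over $R_i(1)$, and are a fixed bump in the rescaled coordinates. Their kernels are bounded in $L^1$ and their symbols have bounded overlap. Interpolation between the exponents $2$ and $\infty$ gives
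$$\Big\|\sum_i\Pi_iG_i\Big\|_r\lesssim(\#I)^{1-2/r}\Big(\sum_i\|G_i\|_r^r\Big)^{1/r},\qquad\sum_i\|\Pi_iH\|_{r,2}^r\lesssim\|H\|_{r,2}^r.\tag{5.2}$$
Now $\mathcal T_i=\Pi_i\mathcal T_i\Pi_i$. By (iii), the total power of $s$ in the resulting bound for $\sum_i\mathcal T_i$ is
$$1+\frac{3(k-1)}2-3+\frac3r-\Big(\frac{3(k-1)}2+e\Big)\Big(1-\frac2r\Big)=\frac{k-2-e(k-1)}{k+1}.$$
This is $0$ for $k=2$ and nonnegative for $k\ge3$, which proves (5.1). ∎

## 6. Proof of the estimate on the curved part

We prove Proposition 5.1. By interpolation with the $L^\infty$ bound of Lemma 3.1, and after renaming $\varepsilon$, it suffices to show for large $\lambda$ that
$$\|\mathcal TH\|_3^3\lesssim\lambda^{C\varepsilon}\,T^{1/2}\lambda^{1/2-k}\|H\|_{3,2}^3.\tag{6.1}$$
Pieces whose multiplier is $O(\lambda^{-k/2})$ satisfy (6.1) by interpolation in Lemma 3.1. We use the following theorem of Bennett, Carbery and Tao [3, §5]; see also [1, Theorem 1.2].

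**Theorem 6.1.** *Let $S_1,S_2,S_3$ be compact pieces of smooth graphs in $\mathbb R^n$, $n\ge3$. Suppose any three unit normals, one from each piece, span a volume at least $\nu>0$. If $R\ge1$ and $\widehat G_i$ is supported within $O(1/R)$ of $S_i$, then on any cube $B$ of side $2R$,*
$$\int_B|G_1G_2G_3|\lesssim R^{\varepsilon-3/2}\prod_{i=1}^3\|G_i\|_2 .$$
*The constant depends only on $n,\varepsilon,\nu$, the size of the pieces and bounds for finitely many derivatives.*

The cited statement concerns extension operators. This form follows by integrating over parallel translates of each $S_i$ and applying Cauchy–Schwarz.

### 6.1. Frequency decomposition

Use a partition of unity in $\vartheta$ at a scale depending on $c$. Pieces supported in $\{|U|>c\}$ have multiplier $O(\lambda^{-k/2})$ by Lemma 4.1(a). For each other piece, Lemma 4.1(c) allows us to rotate the $\vartheta$ coordinates so that
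$$|\partial_1^2\psi|\gtrsim c^2$$
on a fixed neighbourhood of its support.

Let $K$ be a large integer depending on $c$ and $\varepsilon$. Constants may depend on $K$ unless we say otherwise. Let $\phi$ equal $1$ on $[-1,1]$ and vanish outside $[-2,2]$. For $\theta=K^{-J}\ge\lambda^{-1/3}$, $J\ge1$, set
$$\beta_\theta=\phi(U/\theta^2)-\phi(K^2U/\theta^2),$$
omitting the second term for the smallest $\theta$. The symbol $a(1-\phi(K^2U))$ again has multiplier $O(\lambda^{-k/2})$. There are $O(\log\lambda)$ values of $\theta$, so we fix one. On the support of $a\beta_\theta$ we have $|U|\le2\theta^2$, and the multiplier is $O(\mathfrak m)$. Here and below
$$\mathfrak m=\lambda^{-k/2}\theta^{-1/2},\qquad\rho=\lambda^{-1}\theta^{-2}\le\theta .$$

For $1\le j\le J$ and $\ell=K^{-j}$, the *cells of level $j$* are the lattice translates of $[0,\ell)\times[0,K^{-4}\ell)^{k-1}$ in $\vartheta$-space. For $j<J$, each cell is cut in the first coordinate into $K$ *strips*. Each strip is a union of $K^{k-1}$ cells of the next level. For $j=J$, a strip means the cell itself.

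Take a smooth partition of unity adapted to the concentric triples of the cells of level $J$. For a cell or strip $\alpha$, let $a_\alpha$ be $a\beta_\theta$ times the sum of the partition functions of the level $J$ cells in $\alpha$. Let $F_\alpha$ be $\mathcal TH$ formed with the symbol $a_\alpha$. On $\operatorname{supp}a_\alpha$ we have $\vartheta\in3\alpha$.

Let $\tau$ be a cell of level $j$ with centre $\vartheta_\tau$. With $P$ and $\partial_iP$ evaluated at $\vartheta_\tau$, put
$$\|x\|_\tau=\max\big\{\ell^{-2}|x\cdot P|,\ \max_i\ell^{-1}|x\cdot\partial_iP|,\ |x_1|\big\},\qquad B_\tau=\{\|x\|_\tau\le\rho\},\qquad R=(\ell/\theta)^2 .$$
Introduce coordinates $\zeta=(\zeta_*,\zeta',\zeta_n)\in\mathbb R\times\mathbb R^k\times\mathbb R$ by
$$\xi=\lambda\Big(\ell^2\zeta_*e_1+\ell\sum_i\zeta'_i\,\partial_iP+\zeta_nP\Big).$$
In the dual coordinates $B_\tau$ is a cube of side $2R$. For a strip $\alpha\subset\tau$, the function $a_\alpha(\xi/\lambda)$ is supported within $O(1/R)$ of a bounded part of the cone
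$$\zeta_*=\zeta_n\psi_\tau(\zeta'/\zeta_n),\qquad\psi_\tau(q)=\ell^{-2}\big(\psi(\vartheta_\tau+\ell q)-\psi(\vartheta_\tau)-\ell\nabla\psi(\vartheta_\tau)\cdot q\big).\tag{6.2}$$
Its $\zeta$-derivatives of order $d$ are $O(R^d)$. Hence its inverse Fourier transform $h_\alpha$ satisfies
$$|h_\alpha(x)|\lesssim\lambda^n(1+\|x\|_\tau/\rho)^{-N/2}.\tag{6.3}$$

### 6.2. Local $L^2$ bounds

**Lemma 6.2.** *For every strip $\alpha\subset\tau$ and every translate $B$ of $B_\tau$,*
$$\|F_\alpha\|_{L^2(B)}\lesssim\lambda^{C\varepsilon}\,\mathfrak m\,\big(|B|\,T\rho^{-k-1}\ell^{-1}\big)^{1/2}\|H\|_{\infty,2}.$$

*Proof.* We have
$$F_\alpha(x)=\iint\mathcal K(x'-x,t)H(x',t)\,dx'dt,\qquad\mathcal K(x,t)=\int h_\alpha(t\Gamma(y)-x)\chi(y)\,dy .$$
Let $(u_\tau,z_\tau)=y(\vartheta_\tau)$ and $v_\tau=v(\vartheta_\tau)$. For a large constant $C_1$, define
$$Y_\tau=\{y\in\mathbb B:|y-y(\vartheta_\tau)|\le C_1\lambda^\varepsilon\ell\},\qquad\mathcal V=\{t\Gamma(y):1\le t\le2,\ y\in Y_\tau\}+\lambda^\varepsilon B_\tau .$$
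We first show that
$$|\mathcal K(x,t)|\lesssim\lambda^{-10n}(1+|x-t\Gamma_0|)^{-n-1}\qquad(x\notin\mathcal V).\tag{6.4}$$

Split $\chi$ smoothly into three parts:

1. a part supported where $|u-u_\tau|\ge\lambda^\varepsilon\ell$;
2. a part supported where $|u-u_\tau|\le2\lambda^\varepsilon\ell$ and $|z-z_\tau|\ge C_1\lambda^\varepsilon\ell/4$;
3. a part supported in $Y_\tau$.

For the first part, apply stationary phase in $z$ and then integrate by parts in $u$ using (4.1). Each step gains $(\lambda^{1+3\varepsilon}\ell^3)^{-1}\le\lambda^{-3\varepsilon}$. For the second part, each integration by parts in $z$ gains $(\lambda\ell^2)^{-1}\le\lambda^{-1/3}$. For large $N$, both multipliers are thus $O(\lambda^{-100n})$ on $\operatorname{supp}a_\alpha(\cdot/\lambda)$.

The corresponding kernels are $O(\lambda^{-99n})$ everywhere. By (6.3) and $\|x\|_\tau\gtrsim|x|$, they are also $O(\lambda^n(1+|x-t\Gamma_0|)^{-2n-2})$. The geometric mean of these bounds gives (6.4) for the first two parts. For the third part, (6.4) follows directly from (6.3).

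Next we measure $\mathcal V$. The function $P(\vartheta_\tau)\cdot\Gamma$ has a fold at $y(\vartheta_\tau)$ with kernel $\mathbb Rv_\tau$. Together with Lemma 4.1(b), this shows that for $y\in Y_\tau$ and unit vectors $v$,
$$\|d\Gamma(y)v_\tau\|_\tau\lesssim\lambda^{2\varepsilon},\qquad\|d\Gamma(y)v\|_\tau\lesssim\lambda^\varepsilon\ell^{-1},\qquad\|\Gamma(y)\|_\tau\lesssim T\ell^{-2}.$$
Cut $Y_\tau$ into boxes of length $\rho$ along $v_\tau$ and $\rho\ell$ in the $z$ directions. Cut $[1,2]$ into intervals of length $\rho\ell^2/T$. Since $\rho\le\ell$, there are $O(\lambda^{C\varepsilon}T\rho^{-k-1}\ell^{-1})$ products of a box and an interval. The map $(t,y)\mapsto t\Gamma(y)$ sends each into a translate of $O(\lambda^{2\varepsilon})B_\tau$. Therefore
$$|B+\mathcal V|\lesssim\lambda^{C\varepsilon}|B|\,T\rho^{-k-1}\ell^{-1}.$$

Apply the $L^2$ bound of Lemma 3.1 to $H\mathbf 1_{B+\mathcal V}$. By (6.4) and (3.1), the rest of $H$ contributes $O(\lambda^{-10n}T^{1/2}\|H\|_{\infty,2})$ at each point of $B$. This proves the lemma. ∎

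Fix a Schwartz function $W$ with $|W|\ge1$ on $[-1,1]^n$ and $\widehat W$ supported in $\{|\zeta|\le K^{-10}\}$. Let $W_B$ be its affine copy adapted to $B$. Consider the map
$$H\longmapsto(W_BF_\alpha)_{\alpha,B}.$$
Here $\alpha$ ranges over the strips of the level $j$ cells, and $B$ over a tiling by translates of $B_\tau$, where $\tau\supset\alpha$. The volume $|B|$ depends only on the level.

By Plancherel's theorem, this map has norm $O(\mathfrak m)$ from $L^2(L^2_t)$ to $\ell^2(L^2)$. Lemma 6.2 and the decay of $W$ bound it from $L^\infty(L^2_t)$ to $\ell^\infty(L^2)$. Interpolation gives
$$\sum_{\alpha,B}\|W_BF_\alpha\|_2^3\lesssim\lambda^{C\varepsilon}\,\mathfrak m^3\big(|B|\,T\rho^{-k-1}\ell^{-1}\big)^{1/2}\|H\|_{3,2}^3.\tag{6.5}$$

### 6.3. Broad/narrow analysis

Let $\tau$ have level $j<J$. Call three of its strips *separated* if their positions in $\tau$ differ pairwise by at least $4$. At each point,
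$$|F_\tau|\le14\max_{\alpha\subset\tau}|F_\alpha|+K\max_{\text{separated}}|F_{\alpha_1}F_{\alpha_2}F_{\alpha_3}|^{1/3}.$$
To see this, choose $\alpha_1,\alpha_2,\alpha_3$ successively, each maximising $|F_\alpha|$ subject to separation from the earlier choices. All but $14$ strips then satisfy $|F_\alpha|\le|F_{\alpha_3}|$.

The level $j+1$ cells $\tau'$ in a strip $\alpha$ are distinguished by $(\vartheta_2,\dots,\vartheta_k)$. Their triples have bounded overlap. Smooth cutoffs in these variables and in $\xi_n/\lambda$ have kernels of bounded total mass, by a linear change of variables. As in (5.2),
$$\|F_\alpha\|_3^3\lesssim K^{k-1}\sum_{\tau'\subset\alpha}\|F_{\tau'}\|_3^3,$$
with a constant independent of $K$.

Let $\mathcal E_j=\sum_\tau\|F_\tau\|_3^3$, summed over the cells of level $j$. For $j<J$, let $\mathcal B_j$ be the sum of $\int|F_{\alpha_1}F_{\alpha_2}F_{\alpha_3}|$ over all separated triples in these cells. Put $\mathcal B_J=\mathcal E_J$. We have shown that
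$$\mathcal E_j\le C_0K^{k-1}\mathcal E_{j+1}+4K^3\mathcal B_j\qquad(j<J),\tag{6.6}$$
with $C_0$ independent of $K$.

We now check transversality. At $q=\zeta'/\zeta_n$, the cone (6.2) has normal $(1,-\nabla\psi_\tau,\,q\cdot\nabla\psi_\tau-\psi_\tau)$. Consider the three components
$$(1,\ \partial_1\psi_\tau,\ q\cdot\nabla\psi_\tau-\psi_\tau).$$
When $q_2=\dots=q_k=0$, the last two trace the graph of the Legendre transform of $\psi_\tau(\cdot,0)$. This curve has speed and curvature $\sim_c1$. At three points whose $q_1$ coordinates are $(2K)^{-1}$-separated, the determinant of these components is therefore $\gtrsim_cK^{-3}$.

On the Fourier supports of the functions $W_BF_{\alpha_i}$, the $q_1$ coordinates are so separated and $q_2,\dots,q_k=O(K^{-4})$. For large $K$, the lower bound persists there. Apply Theorem 6.1 to these functions and undo the change of coordinates. Since $n-3=k-1$, we obtain
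$$\int_B|F_{\alpha_1}F_{\alpha_2}F_{\alpha_3}|\lesssim R^{(k-1)/2+\varepsilon}|B|^{-1/2}\sum_{i=1}^3\|W_BF_{\alpha_i}\|_2^3 .$$
At level $J$ we have $R=1$, and Bernstein's inequality gives the same bound for $\int_B|F_\tau|^3$.

### 6.4. Summing the pieces

Combining the last display with (6.5) gives, for $1\le j\le J$,
$$\begin{aligned}\mathcal B_j&\lesssim\lambda^{C\varepsilon}(\ell/\theta)^{k-1}\,\lambda^{-3k/2}\theta^{-3/2}\,T^{1/2}(\lambda\theta^2)^{(k+1)/2}\ell^{-1/2}\|H\|_{3,2}^3\\&=\lambda^{C\varepsilon}\,T^{1/2}\lambda^{1/2-k}\,\ell^{k-1}(\theta/\ell)^{1/2}\|H\|_{3,2}^3 .\end{aligned}$$
Take $K$ so large that $C_0\le K^\varepsilon$. Iterating (6.6) yields
$$\mathcal E_1\lesssim\lambda^\varepsilon\sum_{j=1}^JK^{j(k-1)}\mathcal B_j\lesssim\lambda^{C\varepsilon}\,T^{1/2}\lambda^{1/2-k}\|H\|_{3,2}^3 .$$
There are $O(1)$ cells of level $1$, so (6.1) follows. ∎

## 7. Proof of the covering lemma

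We prove Lemma 5.2. For a point $\omega_*$ with coordinate $\vartheta_*$, write $y_*,v_*,b_*,\kappa_*$ for the values of the corresponding functions. Define the norm
$$|(\dot\eta,\dot w)|_*=\kappa_*^{-1}|\dot w|+s^{-2}|v_*\cdot d|+s^{-3/2}|d_z|,\qquad d=\dot\eta+\dot w\,\nabla g_1(y_*),$$
where $d_z$ denotes the last $k-1$ coordinates of $d$. If $\omega_*=\omega\in\mathcal P$, this norm is comparable to the Euclidean norm in the coordinates $\Lambda_\omega^{-1}$.

The same holds for every $\omega_*\in R_\omega(1)$. Indeed, let $y_0,v,b,\kappa$ belong to $\omega$. By (4.2), we have $y_*=y_0+E\tilde y$ with $\tilde y=O(1)$, and $v_*-v$ is a vector of size $O(\sqrt s)$ in the $z$ directions. Hence $b_*=b+O(\sqrt s)$ and $\kappa_*\sim\kappa$. Finally,
$$s^{-3}E^\top\big(\nabla g_1(y_*)-\nabla g_1(y_0)\big)=\kappa^{-1}\nabla\tilde g_1(\tilde y)=O(\kappa^{-1}).$$
These facts give the comparison. So two sets $R_\omega(1)$ that meet define comparable norms.

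Choose a maximal set $I\subset\mathcal P$ for which the sets $R_\omega(c_1)$ are disjoint. If $c_1$ is small, maximality and comparability give (i). Comparability and a volume count give (ii).

*The count for $k\ge3$.* In rescaled coordinates, $\Sigma$ is a graph of bounded slope through the origin. So the projection of $\Sigma\cap R_\omega(c_1)$ to $\vartheta$-space has measure
$$\gtrsim\kappa\,s^{3(k-1)/2}\gtrsim s^{1/2+3(k-1)/2}.$$
These projections are disjoint because $\Sigma$ is a graph over $\vartheta$. This gives (iii).

*The count for $k=2$.* Let $\omega_0,\omega_1\in I$ have data $y_i=(u_i,z_i)$, $w_i$, $v_i$, $b_i$. Put $t=w_1-w_0$, and suppose
$$|z_1-z_0|\le c_2s^{3/2},\qquad|t|\le c_2 .$$
We show that $\omega_0=\omega_1$ if $c_2$, and then $s$, are small. This gives $\#I\lesssim s^{-3/2}$.

Let $\Delta(y,w)=\det\nabla^2\varphi_w(y)$. For a model, $\partial_u\Delta=\pm1+O(\delta)$ with a fixed sign. Computing in the basis $(v_i,e_2)$ and using $|\sigma|\le s^2$, we find
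$$\Delta(y_i,w)=-b_i^2(w-w_i)^2+O(s^2).$$
Since $\Delta(y_1,w_1)=\Delta(y_0,w_0)=0$, there are $p_0,p_1=\pm1+O(\delta)$, of the same sign, such that
$$p_0(u_1-u_0)=b_0^2t^2+O(c_2s^{3/2}),\qquad p_1(u_0-u_1)=b_1^2t^2+O(c_2s^{3/2}).$$
The left sides have opposite signs. It follows that
$$|y_1-y_0|\lesssim c_2s^{3/2},\qquad|b_0t|\lesssim s^{3/4}.$$

Now consider $(\tilde\eta,\tilde w)=\Lambda_{\omega_0}^{-1}(\omega_1)$. We have $|\tilde w|=|t|/\kappa\lesssim s^{1/4}+c_2$, and
$$\tilde\eta=s^{-3}E^\top\big(\nabla\varphi_{w_1}(y_0)-\nabla\varphi_{w_1}(y_1)\big).$$
The second component of $\tilde\eta$ is $O(c_2)$. Since
$$\nabla^2\varphi_{w_1}(y_0)v_0=t\,\nabla^2g_1(y_0)v_0=O(s^{3/4}),$$
the first component is $O(s^{-2}(s^{3/4}s^{3/2}+s^3))=O(s^{1/4})$. Thus $\omega_1\in R_{\omega_0}(c_1)$, which forces $\omega_1=\omega_0$. ∎

## 8. Surfaces with Fourier decay

We prove the positive part of Theorem 1.2, and may assume $a<1$. For $\chi\ge0$, the decay hypothesis gives
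$$\int_{|\xi\cdot\Gamma(y)-c|\le h}\chi(y)\,dy\lesssim h^a\qquad(|\xi|=1,\ c\in\mathbb R,\ 0<h<1).\tag{8.1}$$
This follows by majorising the indicator of an interval by a function with compactly supported Fourier transform.

Suppose the Hessian of a height function vanishes at a critical point. Then the function varies by $O(h)$ on a disc of radius $h^{1/3}$. Suppose instead that the kernel is a line on which the cubic term vanishes. Then the function varies by $O(h)$ on a rectangle with sides $h^{1/4}$ and $h^{1/2}$. Both cases contradict (8.1), since $a>3/4$. So (F) holds throughout $Y$.

It remains to see that $n\le4$. By (F), the map sending a normal vector to its Hessian is injective into the three-dimensional space of binary quadratic forms. So $n\le5$. If $n=5$, the map is bijective. For a unit vector $v$, let $\xi(v)$ be the normal whose Hessian is the form $(v^\perp\cdot y)^2$. Then $\xi(-v)=\xi(v)$, so
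$$v\longmapsto\partial_v^3(\xi(v)\cdot\Gamma)$$
is odd and continuous on the circle. It therefore has a zero, contradicting (F). Hence Theorem 1.1 applies. ∎

## 9. Necessary conditions

**The range in Theorem 1.1.** We first find $y_0$ with $\chi(y_0)>0$ and $\Gamma(y_0)\notin d\Gamma(y_0)\mathbb R^k$. If there were none, then $\Gamma=d\Gamma(X)$ on $\{\chi>0\}$ for a smooth vector field $X$. Take a point where $X\ne0$ and a normal $\xi$ there. The function $\varphi=\xi\cdot\Gamma$ satisfies $X\varphi=\varphi$. So $X$ lies in the kernel of its Hessian, and $\varphi$ vanishes along the integral curve through the point. This contradicts (F).

Thus $(t,y)\mapsto t\Gamma(y)$ is an immersion for $t>0$ and $y$ near $y_0$. Let $f$ be the indicator of the ball of radius $h$ about the origin. For $h\ll2^{-l}\le1$, we have $Mf\gtrsim(2^lh)^k$ on a subset of $\{|x|\sim2^{-l}\}$ of measure $\gtrsim h^{n-k-1}2^{-l(k+1)}$. Consequently
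$$\|Mf\|_p^p\gtrsim h^n\sum_l(2^lh)^{kp-k-1}.$$
For $p\le(k+1)/k$ this is $\gtrsim\log(1/h)\,\|f\|_p^p$, so $M$ is unbounded.

**The threshold in Theorem 1.2.** The following adapts a hypersurface example from [14, 7]. Take $\Gamma(u,z)=(u,z,uz,1+z^2+u^4)$ near the origin, with $\chi(0)>0$.

If $|\xi_3|\le|\xi_4|$, stationary phase in $z$ and the fourth derivative test in $u$ give decay of order $3/4$. If $|\xi_3|>|\xi_4|$, the Hessian determinant $24\xi_4^2u^2-\xi_3^2$ does not vanish for small $u$. So the decay hypothesis holds with $a=3/4$.

Let $f$ be the indicator of a box centred at the origin with sides $Ch^{1/4},Ch,C,Ch$. Suppose $|x_1|\le h^{1/4}$, $|x_2|\le c$, $|x_3|\le1$ and $5/4\le x_4\le3/2$. Choose $t\in[1,2]$ with $x_4=t+x_2^2/t$. Integrating over $|u|\le h^{1/4}$ and $|z-x_2/t|\le h$ gives $Mf(x)\gtrsim h^{5/4}$. Boundedness of $M$ then requires $h^{5/4+1/(4p)}\lesssim h^{9/(4p)}$, that is, $p\ge8/5$. ∎

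## References

1. I. Bejenaru, *The multilinear restriction estimate: a short proof and a refinement*, arXiv:1601.03336.
2. D. Beltran, S. Guo, J. Hickman, A. Seeger, *Sharp $L^p$ bounds for the helical maximal function*, Amer. J. Math. 147 (2025).
3. J. Bennett, A. Carbery, T. Tao, *On the multilinear restriction and Kakeya conjectures*, Acta Math. 196 (2006).
4. J. Bourgain, *Averages in the plane over convex curves and maximal operators*, J. Analyse Math. 47 (1986).
5. J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).
6. S. Buschenhenke, S. Dendrinos, I. A. Ikromov, D. Müller, *Estimates for maximal functions associated to hypersurfaces in $\mathbb R^3$ with height $h<2$: Part I*, Trans. Amer. Math. Soc. 372 (2019).
7. S. Buschenhenke, I. A. Ikromov, D. Müller, *Estimates for maximal functions associated to hypersurfaces in $\mathbb R^3$ with height $h<2$: Part II*, arXiv:2209.07352.
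8. C. Fefferman, *A note on spherical summation multipliers*, Israel J. Math. 15 (1973).
9. S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.
10. A. Greenleaf, *Principal curvature and harmonic analysis*, Indiana Univ. Math. J. 30 (1981).
11. L. Guth, H. Wang, R. Zhang, *A sharp square function estimate for the cone in $\mathbb R^3$*, Ann. of Math. 192 (2020).
12. S. Ham, H. Ko, *Local smoothing and maximal estimates for average over surfaces of codimension 2 in $\mathbb R^4$*, arXiv:2507.22695.
13. I. A. Ikromov, M. Kempe, D. Müller, *Estimates for maximal functions associated with hypersurfaces in $\mathbb R^3$ and related problems of harmonic analysis*, Acta Math. 204 (2010).
14. A. Iosevich, E. Sawyer, A. Seeger, *On averaging operators associated with convex hypersurfaces of finite type*, J. Anal. Math. 79 (1999).
15. H. Ko, S. Lee, S. Oh, *Maximal estimates for averages over space curves*, Invent. Math. 228 (2022).
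16. S. Lee, A. Vargas, *On the cone multiplier in $\mathbb R^3$*, J. Funct. Anal. 263 (2012).
17. M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).
18. J. L. Rubio de Francia, *Maximal functions and Fourier transforms*, Duke Math. J. 53 (1986).
19. E. M. Stein, *Maximal functions. I. Spherical means*, Proc. Nat. Acad. Sci. USA 73 (1976).
20. E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
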